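\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{\textsc{An Eichler--Shimura theory for metaplectic groups}}
\author{Claude}
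\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The real metaplectic group has no genuine finite-dimensional representation, so forms of half-integral weight have no local systems of the usual kind on a Shimura variety. We show that this obstruction disappears in characteristic $p$. Metaplectic Hecke operators act on a double cover of the Igusa tower, and the resulting cohomology is automorphic. In degree one, ordinary forms of half-integral weight are specialisations of the Iwasawa module of this tower. Its Jacobians realise newforms of weight three, with Frobenius acting as a square root of $U_p$. In degree $n$, under a supercuspidal condition at $2$, the cohomology realises automorphic forms of spinorial weight on $GSpin_{2n+1}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\noindent The algebraic side of the Iwasawa theory of modular forms begins with Eichler and Shimura: Hecke operators act on \'etale cohomology, and there they can be compared with Frobenius. In half-integral weight this first step has been missing. On the analytic side, Mercuri \cite{Mercuri} has constructed $p$-adic $L$-functions for metaplectic Siegel forms of any degree, and he singles out the lack of a Galois side as the obstacle to a main conjecture. Weissman's $L$-groups \cite{Weissman} predict what that side should look like, and Galois representations can be borrowed from a linear group through the Shimura correspondence \cite{Shimura73, GI}. Neither provides a variety whose cohomology carries the metaplectic Hecke operators themselves.

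In this paper we give such varieties and compute their cohomology. They live in characteristic $p$. On the Igusa tower the Hodge line bundle is trivial, so its square root defines an \'etale double cover, and the Hecke correspondences of half-integral weight lift to this cover. The simplest case can be stated at once. Let $p$ be an odd prime, put $H(\lambda)=\sum_i\binom{(p-1)/2}{i}^2\lambda^i$, and let $\bar C$ and $\bar I$ be the smooth projective curves over $\F_p$ with equations $y^{2(p-1)}=H(\lambda)$ and $y^{p-1}=H(\lambda)$. Their zeta functions satisfy
\begin{equation}\label{intro}
\frac{Z(\bar C,T)}{Z(\bar I,T)}=\prod_{\eps}\det\bigl(1-T^2U_p\mid S_3(\Gamma_0(2p),\eps)\bigr),
\end{equation}
where $\eps$ runs over the odd Dirichlet characters modulo $p$. Theorem \ref{main} proves this, compatibly with the Hecke operators, for all odd weights, all layers of the tower and all odd squarefree tame levels. In particular it attaches factors of Jacobians to newforms of weight \emph{three}.

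The odd weights have a simple explanation. The Shimura correspondence sends weight $\kappa$ to weight $2\kappa-1$. Classical metaplectic forms have $\kappa\in\frac12+\Z$, whereas the cohomology of a curve sits at $\kappa=2$, and the two are joined by a $p$-adic family. Theorem \ref{iwasawa} makes this precise. The ordinary eigenforms of half-integral weight are specialisations of the Iwasawa module of the tower, and the eigenvalues of their $p$-stabilisations are eigenvalues of Frobenius. Theorem \ref{siegel} establishes the reciprocity law in every degree $n$, for the part of the cohomology cut out by a supercuspidal representation at $2$.

Comparing Hecke traces with point counts goes back to Ihara \cite{Ihara}. For the Igusa tower itself the closest results are those of Mazur--Wiles \cite{MW} on the Iwasawa module, Katz--Mazur \cite{KM} and Ulmer \cite{Ulmer} on the cohomology, and Shin \cite{Shin} in higher dimension. Families of half-integral weight forms were studied by Hida \cite{Hida95}, and the description of their Hecke operators by modular units, which we use, is that of Ramsey \cite{Ramsey}. Our method is to regard the trace of a Hecke operator in half-integral weight as an exponential polynomial in the weight. The Shimura correspondence determines its coefficients, and the same coefficients govern the Lefschetz formula in characteristic $p$.

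We do not prove a main conjecture for the $p$-adic $L$-function of \cite{Mercuri}: the Galois group acting here is that of a finite field. The results in degree one are unconditional. The result in degree $n$ uses Arthur's classification, through \cite{GI, Ishimoto}, and inherits its hypotheses.

Sections \ref{forms} and \ref{tower} construct the tower. Sections \ref{traces} and \ref{reduction} count fixed points over $\C$ and in characteristic $p$. The main theorem is stated and proved in Section \ref{odd} and interpolated in Section \ref{interpolation}. Section \ref{higher} treats general degree.

\section{Modular forms and Hecke correspondences}\label{forms}

\noindent We first write the Hecke operators of half-integral weight in a form that can be reduced modulo $p$.

Fix an odd prime $p$ and an isomorphism $\C\cong\overline{\Q}_p$. Let $v$ be the valuation with $v(p)=1$ and let $\F$ be the residue field. A bar on a number denotes complex conjugation. Unless coefficients are shown, cohomology is \'etale cohomology over $\F$ with coefficients in $\overline{\Q}_l\cong\C$, for an auxiliary prime $l\neq p$. Until Section \ref{higher}, $N$ is an odd squarefree integer prime to $p$, and $\ell$ denotes a prime not dividing $2N$.

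Write $S_\kappa(M,\eps)$ for the cusp forms of weight $\kappa$ and character $\eps$ on $\Gamma_0(M)$, omitting $\eps$ when it is trivial. Put $\theta(z)=\sum_{a\in\Z}q^{a^2}$. Then $S_{k+1/2}(4N)$ consists of the cusp forms $f$ for which $f/\theta^{2k+1}$ is $\Gamma_0(4N)$-invariant. We use the Shimura correspondence in the following form.

\begin{theorem}[Niwa \cite{Niwa}]\label{niwa}
For $k\geq2$ there is an isomorphism $S_{k+1/2}(4N)\cong S_{2k}(2N)$ carrying $T(\ell^2)$ to $T(\ell)$ for every $\ell\nmid2N$.
\end{theorem}

Let $Y$ be the moduli scheme over $\Z_{(p)}$ of elliptic curves $E$ with an embedding $\mu_4\hookrightarrow E$ and a cyclic subgroup of order $N$. These data have no non-trivial automorphisms, and we suppress the level structure from the notation. The curve $Y$ is smooth with geometrically connected fibres, and $Y(\C)=\Gamma_0(4N)\backslash\mathbb{H}$. Let $\omega$ be the bundle of invariant differentials.

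Let $Y_\ell$ classify pairs $(E,D)$, where $D\subset E$ is \'etale locally isomorphic to $\mu_{\ell^2}$. Let $\ph:E\to E/D$ be the quotient map. Its dual $\hat\ph$ is \'etale, even if $\ell=p$. Define $\pi_1,\pi_2:Y_\ell\to Y$ by $\pi_1(E,D)=E$ and $\pi_2(E,D)=E/D$, transporting the level structure by $\ph$. For $\ell\ne p$ both maps are finite \'etale. For $\ell=p$ the map $\pi_1$ is \'etale and identifies the special fibre of $Y_p$ with the ordinary locus $Y^{\ord}\subset Y_{\F_p}$. In either case $Y_\ell$ is smooth with geometrically connected fibres, $Y_\ell(\C)=\Gamma_0(4N\ell^2)\backslash\mathbb{H}$, and $\pi_2(z)=\ell^2z$.

\begin{lemma}\label{unit}
The form $\theta^2$ is a nowhere vanishing section of $\omega$ on $Y$. The function $e_\ell=\theta(z)/\theta(\ell^2z)$ is a unit on $Y_\ell$, and
\begin{equation}\label{square}
\hat\ph^*\bigl(\theta^2(E)\bigr)=e_\ell^2\cdot\theta^2(E/D).
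\end{equation}
\end{lemma}

\begin{proof}
The function $\theta$ has no zero on $\mathbb{H}$, and the $q$-expansions of $\theta^{\pm2}$ and $e_\ell^{\pm1}$ have integer coefficients. The first two claims follow from the $q$-expansion principle. Over $\C$, the isogeny $\hat\ph:\C/\langle1,\ell^2z\rangle\to\C/\langle1,z\rangle$ is induced by the identity, and $\ph$ respects the points $1/4$ because $\ell^2\equiv1\pmod 4$. This gives (\ref{square}).
\end{proof}

Shimura's operator $T(\ell^2)$ is the sum over a double coset, normalised so that $f(\ell^2z)$ occurs with coefficient $\ell^{2k-1}$ \cite[Theorem 1.7]{Shimura73}. On $g=f/\theta^{2k+1}$ it therefore acts by
\begin{equation}\label{hecke}
g\longmapsto\ell^{2k-1}\,\pi_{1*}\bigl(e_\ell^{-2k-1}\,\pi_2^*g\bigr).
\end{equation}

By a \emph{word} we mean a possibly empty sequence $w=(\ell_1,\dots,\ell_a)$ of primes not dividing $2Np$. Given $w$ and $m\geq1$, put $M=\ell_1\cdots\ell_ap^m$. Let $Z$ be the composite of the correspondences $Y_{\ell_1},\dots,Y_{\ell_a}$ and $m$ copies of $Y_p$. Its points are chains of isogenies. We again write $\pi_1,\pi_2$ for the two ends of a chain and $\ph$ for the composite isogeny, which has degree $M^2$. Let $e$ be the product of the units $e_\ell$ along the chain. Then (\ref{square}) and (\ref{hecke}) hold for $Z$, with $e$ and $M$ in place of $e_\ell$ and $\ell$.

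\section{The metaplectic Igusa tower}\label{tower}

\noindent Identity (\ref{square}) is exactly what is needed to lift the Hecke correspondences to a double cover of the Igusa tower.

For $r\geq1$, the Igusa curve $I_r\to Y^{\ord}$ classifies embeddings $\iota:\mu_{p^r}\hookrightarrow E$. Let $a(\iota)\in\omega$ be the differential that pulls back to $dT/T$. Then $a^{p-1}$ is the Hasse invariant $A$. By Igusa's theorems, $A$ has simple zeros at the supersingular points and $I_r$ is totally ramified above them \cite[Chapter 12]{KM}. Put $H=A/\theta^{2(p-1)}$.

\begin{definition}
The curve $C_r$ over $\F_p$ classifies triples $(E,\iota,y)$ with $(E,\iota)\in I_r$ and
\[
y^2=a(\iota)/\theta^2(E).
\]
The group $\G=\{s\in\overline{\Q}_p\mid s^2\in\Z_p^\times\}=\mu_{2(p-1)}\times(1+p\Z_p)$ acts on it over $\F_{p^2}$ by
\[
s\cdot(E,\iota,y)=(E,s^{-2}\iota,sy).
\]
A character $\chi$ of $\G$ is \emph{genuine} if $\chi(-1)=-1$.
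\end{definition}

Thus $C_r\to Y^{\ord}$ is a torsor under $\G/(1+p^r\Z_p)$, and $I_r=C_r/\{\pm1\}$. The first layer has equation $y^{2(p-1)}=H$, so it is totally ramified above the supersingular points. The same then holds for $C_r$, which is consequently geometrically connected. Let $F$ be the Frobenius endomorphism of $C_r$ over $\F_p$.

\begin{proposition}\label{lift}
The rule
\[
(E,D,\iota,y)\longmapsto(E/D,\ \hat\ph^{-1}\circ\iota,\ e_\ell\,y)
\]
lifts $Y_\ell$ to a $\G$-equivariant correspondence on $C_r$, defined over $\F_p$. For $\ell=p$ it is the graph of $F^2$.
\end{proposition}

\begin{proof}
Since $\hat\ph$ is \'etale it is an isomorphism on formal groups, so $\iota'=\hat\ph^{-1}\circ\iota$ is defined. By (\ref{square}) we have $a(\iota')=\hat\ph^*a(\iota)=(e_\ell y)^2\theta^2(E/D)$. Hence the rule takes values in $C_r$, and it visibly commutes with $\G$.

For $\ell=p$ the isogenies $\ph$ and $\hat\ph$ are the squares of Frobenius and Verschiebung, so $(E/D,\iota')=(E^{(p^2)},\iota^{(p^2)})$. The $q$-expansion of $e_p$ is congruent to $\theta^{1-p^2}$, and that of $A$ is $1$. Hence $e_p=H^{(p+1)/2}=y^{p^2-1}$ modulo $p$, and $e_py=y^{p^2}$.
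\end{proof}

For $j\geq0$ let $\mathcal{V}_j$ be the local system with fibres $\Sym^jH^1(E)$. For $\ell\neq p$, the lifted correspondence and the map $\ph^*$ define an operator $T_\ell=\pi_{1*}\pi_2^*$ on $H^i_c(C_r,\mathcal{V}_j)$, which commutes with $F$ and $\G$. If $\chi$ is a character of $\G/(1+p^r\Z_p)$, let $H^i_c(j,\chi)$ be the subspace on which $s^*=\chi(s)$ for all $s\in\G$. Let
\[
H_!(j,\chi)=\operatorname{im}\bigl(H^1_c(j,\chi)\to H^1(C_r,\mathcal{V}_j)\bigr).
\]
By Deligne \cite{Deligne}, the eigenvalues of $F^2$ on $H_!(j,\chi)$ have absolute value $p^{j+1}$. Those on the kernel of $H^1_c\to H_!$ have smaller absolute value, those on $H^2_c$ have larger absolute value, and $H^0_c=0$. For $j=0$, the space $H_!(0,\chi)$ is the $\chi$-part of $H^1(\bar C_r)$, where $\bar C_r$ is the smooth compactification.

\begin{lemma}\label{semisimple}
The space $H_!(0,\chi)$ is a semisimple module for $F^2$ and the $T_\ell$.
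\end{lemma}

\begin{proof}
Passing to the dual isogeny is an involution $x\mapsto x'$ of $Y_\ell$ that exchanges $\pi_1$ and $\pi_2$. By (\ref{square}) we have $e_\ell(x)e_\ell(x')=\pm\ell$, and the sign is constant because $Y_\ell$ is connected. So the transpose of $T_\ell$ is the product of $T_\ell$ and an element of $\G$. The $\Q$-algebra of endomorphisms of the Jacobian of $\bar C_r$ generated by the $T_\ell$, $\G$ and $F^{\pm2}$ is therefore stable under the Rosati involution. That involution is positive, so the algebra is semisimple.
\end{proof}

\section{Tracing the Hecke operators}\label{traces}

\noindent We now take traces on both sides of Theorem \ref{niwa} and let the weight vary. Fix $w$ and $m\geq 1$.

An \emph{exponential polynomial} is a finite sum $\sum_bP_b(k)b^k$ with polynomial coefficients $P_b$ and distinct non-zero bases $b$. Its values at all large integers determine the $P_b$. Put
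\[
\mathcal{W}=\{\rho\in\C\mid v(\rho)=0,\ \rho\bar\rho=M\},
\]
and call a base \emph{extreme} if it equals $\bar\rho^{\,2}$ for some $\rho\in\mathcal{W}$. An extreme base has $v(b)\neq v(\bar b)$, so it is not a real multiple of a root of unity. We write $\sim$ between exponential polynomials that have the same coefficient at every extreme base. Finally, put
\[
\Fix=\{x\in Z(\C)\mid\pi_1(x)=\pi_2(x),\ v(e(x))=0\}.
\]

\begin{proposition}\label{halftrace}
The set $\Fix$ is finite, $e(\Fix)\subset\mathcal{W}$, and
\[
\tr\bigl(T(\ell_1^2)\cdots T(\ell_a^2)T(p^2)^m\mid S_{k+1/2}(4N)\bigr)\sim\sum_{x\in\Fix}\frac{\overline{e(x)}^{\,2k-1}}{e(x)^2-\overline{e(x)}^{\,2}}.
\]
\end{proposition}

\begin{proof}
Each component of $Z(\C)$ gives a double coset operator, to which we apply Shimura's trace formula \cite[Theorem 4.5]{Shimura74}. Its terms are indexed by scalar, parabolic, hyperbolic and elliptic classes. In the first three cases the automorphy factor at a fixed cusp is a real multiple of a root of unity, and the remaining data are periodic or linear in $k$. These terms have no extreme base. The elliptic terms are the holomorphic Lefschetz terms of the isolated fixed points in $Z(\C)$.

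At any fixed point, $\ph$ is an endomorphism of degree $M^2$, and by (\ref{square}) its dual acts on $\omega$ by $e^2$. Hence $e\bar e=M$, and $\ph$ acts by $\bar e^2$. By the Kodaira--Spencer isomorphism, the derivative of $\pi_2\circ\pi_1^{-1}$ is $\bar e^4/M^2=\bar e^2/e^2$. In particular the points of $\Fix$ are isolated. By (\ref{hecke}), the term of an isolated fixed point is
\[
\frac{M^{2k-1}e^{-2k-1}}{1-\bar e^2/e^2}=\frac{\bar e^{\,2k-1}}{e^2-\bar e^2}.
\]
Its base $\bar e^2$ is extreme exactly when $v(e)=0$.
\end{proof}

Let $\mathcal{T}$ be the set of integers $t$ with $t^2<4M$ and $p\nmid t$. For $t\in\mathcal{T}$ let $u_t\in\Z_p^\times$ be the unit root of $X^2-tX+M$. The other root is $\bar u_t$. Put $T(w)=T(\ell_1)\cdots T(\ell_a)$.

\begin{proposition}\label{inttrace}
There are rational numbers $c(t)=c(-t)$, depending only on $t$, $w$, $m$ and $N$, with the following properties.
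\begin{enumerate}
\item[(i)] As a function of $k$,
\[
\tr\bigl(T(w)T(p)^m\mid S_{2k}(2N)\bigr)\sim\sum_{t\in\mathcal{T}}c(t)\frac{\bar u_t^{\,2k-1}}{u_t-\bar u_t}.
\]
\item[(ii)] Let $\kappa\geq3$ and $r\geq1$, and let $\eps$ be a character modulo $p^r$ with $\eps(-1)=(-1)^\kappa$. Then, as $m\to\infty$,
\[
\tr\bigl(T(w)U_p^m\mid S_\kappa(2Np^r,\eps)\bigr)=-\sum_{t\in\mathcal{T}}c(t)\,\eps(u_t)\frac{u_t^{\kappa-1}-\bar u_t^{\,\kappa-1}}{u_t-\bar u_t}+O(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use the Eichler--Selberg formula in the form \cite[Theorem 2.2]{SV}, which allows the index of the operator to share a factor with the level. Take level $2Np^r$ with $r\geq0$, and an index $M'$ prime to $2N$. The elliptic term of $\tr T(M')$ is
\[
-\sum_{t^2<4M'}h(t,M')\,\eps_t\,\frac{\rho^{\kappa-1}-\bar\rho^{\,\kappa-1}}{\rho-\bar\rho},\qquad\rho+\bar\rho=t,\quad\rho\bar\rho=M'.
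\]
Here $h(t,M')$ is a weighted class number, which is even in $t$ and depends only on $t$, $M'$ and $N$. If $r=0$ then $\eps_t=1$. If $r\geq1$ and $p\mid M'$, then $\eps_t=0$ for $p\mid t$, and otherwise $\eps_t$ is the value of $\eps$ at the unit root.

For $r=0$ the remaining terms have real bases. For $r\geq1$ and $p\mid M'$ the identity term vanishes. The hyperbolic term is then a bounded combination of the numbers $\min(d,M'/d)^{\kappa-1}$, where $d$ runs over the divisors of $M'$ prime to $p$. It is thus bounded in terms of the prime-to-$p$ part of $M'$.

The Hecke relations give $T(w)T(p)^m=\sum_{d^2\mid M}b_d\,\eps(d)d^{\kappa-1}T(M/d^2)$, with integers $b_d$ independent of $\kappa$, $r$ and $\eps$. When $r\geq1$ we have $T(p)=U_p$, and only $d$ prime to $p$ occur. Both claims follow with
\[
c(t)=\sum_{d^2\mid M,\ d\mid t}b_d\,d\,h(t/d,M/d^2).
\]
For (i), note that a term with $p\mid t$ has no extreme base, since neither of its roots is a unit.
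\end{proof}

For $\rho\in\mathcal{W}$, let $\nu(\rho)$ be the number of $x\in\Fix$ with $e(x)=\rho$. The next identity says that the two square roots of $e^2$ occur equally often, unless $e^2$ is a square in its own quadratic field.

\begin{proposition}\label{count}
Let $\rho\in\mathcal{W}$ and $t=\rho+\bar\rho$. Then
\[
\nu(\rho)-\nu(-\rho)=\begin{cases}2t\,c(t)&\text{if }t\in\Z,\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
The traces in Propositions \ref{halftrace} and \ref{inttrace}(i) are equal by Theorem \ref{niwa}. Compare the coefficients of $(\bar\rho^{\,2})^k$. In the first trace this coefficient is
\[
\frac{\nu(\rho)-\nu(-\rho)}{\bar\rho\,(\rho^2-\bar\rho^2)}.
\]
In the second it is zero unless $t\in\Z$. In that case $t\in\mathcal{T}$ and $\rho=u_t$, and the terms $\pm t$ together give $2c(t)/\bigl(\bar\rho(\rho-\bar\rho)\bigr)$.
\end{proof}

\section{Reduction of fixed points}\label{reduction}

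\noindent The set $\Fix$ was defined over $\C$. This section shows that it also computes traces on the tower.

\begin{lemma}\label{bijection}
Reduction modulo $p$ is a bijection from $\Fix$ to the set of fixed points in $Z(\F)$. For $x\in\Fix$ we have $e(x)\in\G$, and the lifted correspondence acts on the fibre of $C_r$ at $x$ by $e(x)$.
\end{lemma}

\begin{proof}
Let $x\in\Fix$. Since $e^2\neq\bar e^2$, the curve at $x$ has complex multiplication, so the chain of isogenies extends over $\overline{\Z}_p$. Since $e^2$ is a unit, $\hat\ph$ is \'etale, and hence so is the dual of each isogeny in the chain. This says that $x\in Z(\overline{\Z}_p)$.

Conversely, $\pi_1:Z\to Y$ is \'etale, while $d\pi_2=0$ on the special fibre because $m\geq1$. So the scheme $\{\pi_1=\pi_2\}$ is \'etale over $\Z_{(p)}$ along its special fibre, and each fixed point over $\F$ lifts uniquely. The lift lies in $\Fix$ because $e$ is a unit on $Z$.

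The formal group at $x$ is of multiplicative type, so $\hat\ph$ acts on it by an element of $\Z_p^\times$. By (\ref{square}) this element is $e(x)^2$. The rule of Proposition \ref{lift} thus sends $(\iota,y)$ to $(e(x)^{-2}\iota,e(x)y)$.
\end{proof}

Put $T_w=T_{\ell_1}\cdots T_{\ell_a}$.

\begin{proposition}\label{lefschetz}
For all sufficiently large $m$,
\[
\sum_i(-1)^i\tr\bigl(T_wF^{2m}\mid H^i_c(j,\chi)\bigr)=\sum_{\rho\in\mathcal{W}\cap\G}\nu(\rho)\,\chi(\rho)\,\frac{\rho^{2j+2}-\bar\rho^{\,2j+2}}{\rho^2-\bar\rho^2}.
\]
\end{proposition}

\begin{proof}
Fujiwara's theorem \cite{Fujiwara} applies to a finite \'etale correspondence over a finite field, acting on a local system. It says that, after composition with a large power of Frobenius, the trace on compactly supported cohomology is the sum of the traces on the fibres at the fixed points. Apply it on $Y^{\ord}$ over $\F_{p^2}$, to the tensor product of $\mathcal{V}_j$ with the sheaf of functions $f$ on $C_r$ satisfying $f(sc)=\chi(s)f(c)$. By Lemma \ref{bijection}, the fixed points are indexed by $\Fix$, and the second factor contributes $\chi(e(x))$. The eigenvalues of $\ph^*$ on $H^1(E)$ are $e(x)^2$ and its conjugate, which gives the trace on $\mathcal{V}_j$.
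\end{proof}

\section{Odd weights}\label{odd}

\subsection{The main theorem}

\noindent A genuine character $\chi$ of finite order restricts to an odd character $\eps$ of $\Z_p^\times$, which we view as a Dirichlet character. Every odd $\eps$ has exactly two extensions to $\G$.

\begin{theorem}\label{main}
Let $j\geq0$, and let $\chi$ be a genuine character of finite order whose restriction $\eps$ has conductor $p^r$. After semisimplification there is an isomorphism
\[
H_!(j,\chi)\cong S_{2j+3}(2Np^r,\eps)
\]
carrying $T_\ell$ to $T(\ell)$ for all $\ell\nmid2Np$, and $F^2$ to $U_p$. For $j=0$ no semisimplification is needed.
\end{theorem}

Let $P_r$ be the Prym variety of the double cover $\bar C_r\to\bar I_r$. It is an abelian variety over $\F_p$.

\begin{corollary}\label{prym}
We have
\[
\det\bigl(1-TF\mid H^1(P_r)\bigr)=\prod_\eps\det\bigl(1-T^2U_p\mid S_3(2Np^{r(\eps)},\eps)\bigr),
\]
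where $\eps$ runs over the odd characters modulo $p^r$ and $p^{r(\eps)}$ is the conductor of $\eps$. Moreover, let $f$ be a newform of weight $3$ and level $2Np^r$, with character of conductor $p^r$ and coefficient field $K_f$. Then $P_r$ has an isogeny factor $A_f$ over $\F_p$, of dimension $[K_f:\Q]$, on which $K_f$ acts with $T_\ell=a_\ell(f)$ and $F^2=a_p(f)$.
\end{corollary}

\begin{proof}
The space $H^1(P_r)$ is the sum of the $H_!(0,\chi)$ over genuine $\chi$. Frobenius conjugates $s\in\G\setminus\Z_p^\times$ to $-s$, so it exchanges the two spaces belonging to a given $\eps$. This gives the formula. The operators $T_\ell$, $F^2$ and $\Z_p^\times$ are defined over $\F_p$. As a module for them, $H^1(P_r)$ is two copies of $\bigoplus_\eps S_3(2Np^{r(\eps)},\eps)$. By multiplicity one, the factor $K_f$ of the algebra they generate cuts out a subspace of dimension $2[K_f:\Q]$.
\end{proof}

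\begin{example}
For $N=1$, Jacobi's identity $\theta^2=\sum_i\binom{2i}{i}^2(\lambda/16)^i$ holds for a coordinate $\lambda$ on $Y$. Lucas's congruence then shows that $H=\theta^{2(1-p)}$ is the polynomial of the introduction, so Corollary \ref{prym} gives (\ref{intro}).

As a check take $p=5$, so that $H=(\lambda+2)^2+2$. The space $H_!(0,\chi)$ is a line, on which $F^2$ acts by $-\sum_{\lambda\in\F_{25}}\chi(H(\lambda)^3)$. The sum is $\eps(8)$ times a Jacobi sum equal to $-5$, so $F^2=-5\eps(2)$. The Eichler--Selberg formula gives the same value for $U_5$ on the line $S_3(10,\eps)$.
\end{example}

\subsection{Proof of Theorem \ref{main}}

\noindent Because $\chi$ is genuine, the terms $\rho$ and $-\rho$ in Proposition \ref{lefschetz} combine to a multiple of $\nu(\rho)-\nu(-\rho)$. By Proposition \ref{count} only the pairs $\pm u_t$ survive. Since $u_t^2-\bar u_t^2=t(u_t-\bar u_t)$, for large $m$ we get
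\begin{align*}
\sum_i(-1)^i\tr\bigl(T_wF^{2m}\mid H^i_c(j,\chi)\bigr)&=\sum_{t\in\mathcal{T},\ t>0}2t\,c(t)\,\eps(u_t)\frac{u_t^{2j+2}-\bar u_t^{\,2j+2}}{t(u_t-\bar u_t)}\\
&=\sum_{t\in\mathcal{T}}c(t)\,\eps(u_t)\frac{u_t^{2j+2}-\bar u_t^{\,2j+2}}{u_t-\bar u_t}.
\end{align*}
By Proposition \ref{inttrace}(ii) with $\kappa=2j+3$, this equals $-\tr(T(w)U_p^m\mid S)+O(1)$, where $S=S_{2j+3}(2Np^r,\eps)$.

Both traces are finite sums $\sum_bc_bb^m$. A bounded sum of this kind has $c_b=0$ whenever $|b|>1$, so the terms with $|b|=p^{j+1}$ agree. On the geometric side these terms make up $-\tr(T_wF^{2m}\mid H_!(j,\chi))$. On the other side they make up the whole trace, because $\eps$ has conductor $p^r$ and so every eigenvalue of $U_p$ has absolute value $p^{j+1}$ \cite[Theorem 4.6.17]{Miyake}. Hence
\[
\tr\bigl(T_wF^{2m}\mid H_!(j,\chi)\bigr)=\tr\bigl(T(w)U_p^m\mid S\bigr)
\]
for every word $w$ and every $m\geq0$. In characteristic zero, traces determine the semisimplification of a module. The module $S$ is semisimple by the theory of newforms, so the last claim follows from Lemma \ref{semisimple}. \qed

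\section{$p$-adic interpolation}\label{interpolation}

\noindent The finite layers of the tower see odd weights. We now pass to the limit and recover the forms of half-integral weight.

Let $X_r=\varprojlim_aP_r(\F)[p^a]$, and let $X=\varprojlim_rX_r$ be the limit under the norm maps. Let $\Lambda$ be the part of $\Z_p[[\G]]$ on which $-1\in\G$ acts as $-1$. We let $T_\ell$, $F$ and $\G$ act through the endomorphisms of $P_r$ that induce our operators on $H^1$. Then $X$ is a $\Lambda$-module, and $T_\ell$ and $F^2$ are $\Lambda$-linear. The next lemma follows the treatment of the Igusa tower in \cite{MW}.

\begin{lemma}\label{control}
The module $X$ is finitely generated and projective over $\Lambda$, and its coinvariants under $1+p^r\Z_p$ are $X_r$.
\end{lemma}

\begin{proof}
Let $O_r$ be the complement of the supersingular points in $\bar C_r$. At a cusp the universal curve is a quadratic twist of a Tate curve. So $O_r\to O_1$ is \'etale, with Galois group the $p$-group $\Gamma_r=(1+p\Z_p)/(1+p^r\Z_p)$. The complex $R\Gamma_c(O_r,\Z_p)$ is perfect over $\Z_p[\Gamma_r]$, and its derived coinvariants under a subgroup compute the complex of the quotient curve (see \cite[\S1]{Crew}). As $O_1$ is a smooth affine curve, $H^i_c(O_1,\F_p)=0$ for $i\neq1$. Hence $H^1_c(O_r,\Z_p)$ is free over $\Z_p[\Gamma_r]$, and its invariants under a subgroup are the cohomology of the quotient curve.

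The element $-1$ fixes every supersingular point. The minus part of $H^1_c(O_r,\Z_p)$ is therefore that of $H^1(\bar C_r,\Z_p)$, which is $\Hom(X_r,\Z_p)$. Dualising and taking the limit, $X$ is free of finite rank over $\Z_p[[1+p\Z_p]]$, with the stated coinvariants. It is projective over $\Lambda$ because $2(p-1)$ is prime to $p$.
\end{proof}

For $k\geq2$ choose a basis of $S_{k+1/2}(4N)$ consisting of eigenforms for all $T(\ell^2)$, with eigenvalues $\lambda_f(\ell)$. Let $\mathcal{B}_k$ be the set of its members for which $\lambda_f(p)$ is a $p$-adic unit. For $f\in\mathcal{B}_k$ let $\alpha_f$ be the unit root of $x^2-\lambda_f(p)x+p^{2k-1}$. This is the eigenvalue of the ordinary $p$-stabilisation of $f$. Let $\chi_k$ be the genuine character $s\mapsto s^{2k-3}$.

\begin{theorem}\label{iwasawa}
\begin{enumerate}
\item[(i)] For every $k\geq2$, the semisimplification of $X\otimes_{\Lambda,\chi_k}\overline{\Q}_p$ is a sum of lines indexed by $f\in\mathcal{B}_k$. On the line of $f$, the operator $T_\ell$ acts by $\lambda_f(\ell)$ and $F^2$ acts by $\alpha_f$.
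\item[(ii)] The Fitting ideal of the $\Lambda$-module $\varprojlim_rP_r(\F_{p^2})[p^\infty]$ is generated by a measure $\mathcal{L}\in\Lambda$ satisfying
\[
\int_\G\chi_k\,d\mathcal{L}=\prod_{f\in\mathcal{B}_k}(1-\alpha_f)\qquad(k\geq2).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $w$ and $m\geq0$, and let $\tau\in\Lambda$ be the trace of $T_wF^{2m}$ on $X$. An endomorphism of $P_r$ has the same trace on $l$-adic and on crystalline cohomology, and $X_r$ is dual to the unit-root part of the latter. So Lemma \ref{control} and Theorem \ref{main} give, for $\chi$ of finite order,
\[
\tau(\chi)=\tr\bigl(T(w)U_p^m\mid S_3^{\ord}(2Np^r,\eps)\bigr).
\]
By Hida theory \cite{Hida86, Wiles} there is $\tau'\in\Z_p[[\Z_p^\times]]$ whose value at $x\mapsto x^\kappa\eps(x)$ is the trace of $T(w)U_p^m$ on $S^{\ord}_\kappa(2Np^r,\eps)$, for all $\kappa\geq2$ and $r\geq1$. Thus $\tau(\chi)=\tau'(x^3\chi|_{\Z_p^\times})$ for all genuine $\chi$ of finite order, and hence for all continuous genuine $\chi$.

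At $\chi_k$ this is the trace on $S_{2k}^{\ord}(2Np)$. Forms that are new at $p$ have slope $k-1>0$, so this space consists of the ordinary stabilisations of forms of level $2N$. Theorem \ref{niwa} now gives (i).

For (ii), we have $P_r(\F_{p^2})[p^\infty]\cong X_r/(1-F^2)X_r$, compatibly with the norms. The limit is $X/(1-F^2)X$, whose Fitting ideal is generated by $\mathcal{L}=\det_\Lambda(1-F^2\mid X)$. The values of $\mathcal{L}$ are given by (i).
\end{proof}

\section{Siegel modular forms}\label{higher}

\subsection{The tower and the theorem in degree $n$}

\noindent The argument used only a square root of $\omega$ and a Shimura correspondence in all large weights. Both are available in degree $n$.

Let $G=Sp_{2n}$, let $\tilde G$ be its metaplectic double cover, and put $d=n(n+1)/2$. Let $V$ be the sum of $2n+1$ squares, so that $SO(V)$ is compact at infinity and split at every odd prime. Fix an everywhere unramified additive character of $\A/\Q$, with sign chosen so that holomorphic discrete series correspond to the compact group under the local Shimura correspondence. For odd $\ell$, the Satake isomorphisms identify the genuine spherical Hecke algebra of $\tilde G(\Q_\ell)$ with the spherical Hecke algebra of $SO(V)(\Q_\ell)$. Let $\mathcal{H}$ be the tensor product of these algebras over $\ell\nmid2p$.

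Fix an irreducible symplectic representation of dimension $2n$ of the Weil group of $\Q_2$. Let $\sigma$ and $\sigma'$ be representations of $\tilde G(\Q_2)$ and $SO(V)(\Q_2)$ with this parameter \cite{GS}. Both are supercuspidal.

\paragraph{The tower.} For small open $K\subset G(\Z_2)$, let $Y_K$ be the moduli scheme over $\overline{\Z}_p$ of principally polarised abelian schemes $A$ of dimension $n$ with symplectic level $K$. It is smooth with irreducible fibres \cite{FC}. Let $\mathcal{E}$ be the Hodge bundle and $\omega=\det\mathcal{E}$. A splitting of $\tilde G$ near the identity of $G(\Z_2)$ gives the bundle $\omega^{1/2}$ of forms of weight $\frac12$ on the generic fibre. It is algebraic by the Riemann existence theorem. Over a finite extension of $\Z_p$ the special fibre is a principal prime divisor on a regular scheme. After enlarging the base, $\omega^{1/2}$ therefore extends uniquely to a square root of $\omega$ on $Y_K$.

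A double coset in $\tilde G(\A_f)$ gives a correspondence, a symplectic quasi-isogeny $\beta:\pi_1^*A\to\pi_2^*A$, and an isomorphism $\eta:\pi_2^*\omega^{1/2}\to\pi_1^*\omega^{1/2}$ with $\eta^2=\det\beta^*$. If the double coset is trivial at $p$, then $\eta$ is an integral isomorphism because its square is.

At $p$, let $R$ be the double coset of a fixed lift of $\operatorname{diag}(pI_n,p^{-1}I_n)$. Here $\beta=p^{-1}\ph$, where $\ph:A\to A/D$. As in Section \ref{forms} we take the model on which $D$ is isotropic and \'etale locally isomorphic to $\mu_{p^2}^n$. On it $p\beta^{-1}$ is an \'etale isogeny, so $p^{-n/2}\eta$ is an integral isomorphism.

Let $C_{K,r}$ be the variety over $\F$ of triples $(A,\iota,y)$. Here $A$ is ordinary, $\iota:\mu_{p^r}^n\hookrightarrow A$ is taken modulo $SL_n(\Z/p^r)$, and $y\in\omega^{1/2}$ is a square root of the generator of $\omega$ defined by $\iota$. An element $s\in\G$ multiplies $\det\iota$ by $s^{-2}$ and $y$ by $s$. Correspondences prime to $p$ lift by the rule $(\iota,y)\mapsto(\beta\iota,\eta^{-1}y)$, and $R$ lifts to the morphism
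\[
\Phi(A,\iota,y)=\bigl(A^{(p^2)},\ (p\beta^{-1})^{-1}\iota,\ p^{n/2}\eta^{-1}y\bigr).
\]
The morphism $\Phi$ commutes with $\G$ and with the correspondences prime to $p$. A power of $\Phi$ is the Frobenius of a model over a finite field.

For a dominant weight $\xi$ of $G$, let $\mathcal{V}_\xi$ be the associated local system, on which the correspondences act through $\beta^*$. For a genuine character $\chi$ of $\G/(1+p^r\Z_p)$ put
\[
H^i(\xi,\chi)=\Hom_{\tilde G(\Q_2)}\Bigl(\sigma,\ \varinjlim_KH^i_c(C_{K,r},\mathcal{V}_\xi)[\chi]\Bigr).
\]

\paragraph{Forms of spinorial weight.} Let $W$ be the representation of $Spin(V)$ with highest weight $\xi+(\frac12,\dots,\frac12)$. Write $\Z_p^{2n+1}=L\oplus L_0\oplus L^*$, with $L$ and $L^*$ isotropic of rank $n$ and in duality, and $L_0$ orthogonal to both. Let $u$ act on the three summands by $p^{-1}$, $1$ and $p$. Let $K_p=SO(V)(\Z_p)$, and let $J\subset K_p$ be the stabiliser of $L$ modulo $p^r$.

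Every $g\in Ju^mJ$, for $m\geq0$, has an Iwahori decomposition $g=n^-u^man^+$ with $a\in GL(L)$ and $n^-\equiv1\pmod{p^r}$. A square root $s\in\G$ of $\det a$ determines a lift $\tilde g\in Spin(V)(\overline{\Q}_p)$, namely the one whose highest matrix coefficient in the spin representation is $p^{-mn/2}s$. This coefficient is multiplicative modulo $1+p^r\Z_p$. So
\[
\varrho(g)=\chi(s)W(\tilde g),
\]
which does not depend on the sign of $s$, is a representation of the semigroup $\bigcup_mJu^mJ$.

Consider the functions $f:SO(V)(\Q)\backslash SO(V)(\A_f)\to W$ that are smooth at $2$, spherical away from $2p$, and satisfy $f(gj)=\varrho(j)^{-1}f(g)$ for $j\in J$. The double coset $JuJ$ gives an operator $U$ on them. Let $S(\xi,\chi)$ be the part of the multiplicity space of $\sigma'$ on which $U$ is invertible.

These are classical automorphic forms up to a twist. Indeed, let $s^2$ be the image of the spinor norm under $\A_f^\times/\Q_{>0}^\times\to\Z_p^\times$. Pulling $f$ back to $GSpin(V)$ and dividing by $s\chi(s)$ gives an algebraic automorphic form of weight $W$ and nebentypus $\chi|_{\Z_p^\times}$. For $n=1$ it is a quaternionic form of odd weight.

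\begin{theorem}\label{siegel}
There are a sign $\eps_0$ and a root of unity $c$, independent of $\xi$ and $\chi$, with the following property. Let $\Phi$ act on $S(\xi,\chi)$ as $cp^{n/2}U$, and put $|\xi|=\sum_i\xi_i$. Then, in the Grothendieck group of $\mathcal{H}[\Phi]$-modules,
\[
\sum_a(-1)^{a-d}\,[H^a(\xi,\chi)]=\begin{cases}[S(\xi,\chi)]&\text{if }(-1)^{|\xi|}\bigl(i\chi(i)\bigr)^n=\eps_0,\\0&\text{otherwise.}\end{cases}
\]
\end{theorem}

Here $i=\sqrt{-1}\in\G$, and $i\chi(i)=\pm1$ because $\chi$ is genuine. The sign condition comes from the root number in the Shimura--Waldspurger correspondence.

\subsection{Proof of Theorem \ref{siegel}}

\noindent We follow Sections \ref{traces}--\ref{odd}, with exponential polynomials in $n$ variables. Fix an element of $\mathcal{H}$. Let $h$ and $h'$ be its products with matrix coefficients at $2$ that have trace $1$ on $\sigma$ and $\sigma'$ respectively, and trace $0$ on all other irreducible representations. Let $R'$ be the operator on $SO(V)(\Q_p)$ matching $R$, and fix $m\geq1$.

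\paragraph{The spectral identity.} Let $\mu\in(\frac12+\Z)^n$ be decreasing, with $\mu_n$ and all $\mu_i-\mu_{i+1}$ large, and put $[\mu]=\sum_i(\mu_i-\frac12)$. Let $\mathcal{S}_\mu$ be the space of holomorphic genuine cusp forms with infinitesimal character $\mu$, that is, of weight $(\mu_1+1,\dots,\mu_n+n)$. Let $\mathcal{A}_\mu$ be the space of automorphic forms on $SO(V)$ with the same infinitesimal character.

Both discrete spectra are partitioned by Arthur parameters \cite[Theorem 1.1]{GI}, \cite{Ishimoto}. A parameter with infinitesimal character $\mu$ is generic. If its packet at $2$ contains $\sigma$ or $\sigma'$, it is a single cuspidal representation $\Pi$ of $GL_{2n}$ of symplectic type. On $SO(V)$, each member of the packet of such a $\Pi$ occurs once \cite{Ishimoto}. On $\tilde G$, a member occurs once if the product of its local signs is the root number $\eps(\frac12,\Pi)$, and does not occur otherwise \cite[Theorem 1.4]{GI}.

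At odd primes our representations are unramified, so their signs and root numbers are $1$. At $2$ both are fixed. At infinity the sign does not depend on $\mu$, and the root number is $\prod_ai^{2\mu_a+1}=(-1)^{[\mu]+n}$. So there is a constant sign $\eps_1$ with
\begin{equation}\label{spectral}
\tr(hR^m\mid\mathcal{S}_\mu)=\tfrac12\bigl(1+\eps_1(-1)^{[\mu]}\bigr)\tr(h'R'^m\mid\mathcal{A}_\mu).
\end{equation}

\paragraph{Extreme terms.} Call $t\in(\C^\times)^n$ \emph{extreme} if $v(t_a)=m$ for all $a$. Then $t_at_b\neq1$ for all $a,b$. Given $\eta$ with $\eta^2=\prod_at_a$, put $t^\mu=\eta\prod_at_a^{\mu_a-1/2}$ and
\[
E_\mu(t,\eta)=\frac{\sum_{w\in\mathfrak{S}_n}\sgn(w)\,t^{w\mu}}{\prod_a(t_a-t_a^{-1})\prod_{a<b}(t_a+t_a^{-1}-t_b-t_b^{-1})},\qquad\Delta(t,\eta)=\eta^{-1}\prod_a(1+t_a),
\]
extended by continuity when some $t_a$ coincide. As a function of $\mu$, the expression $E_\mu(t,\eta)$ is a non-zero exponential polynomial whose bases are the permutations of $t$. It is odd in $\eta$, and
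\begin{equation}\label{minus}
E_\mu(-t,i^n\eta)=(-1)^{d+[\mu]}\,i^nE_\mu(t,\eta).
\end{equation}

On the left of (\ref{spectral}) apply the simple trace formula for covering groups \cite[\S6]{Li}, with a pseudo-coefficient of the holomorphic discrete series at infinity. For $\mu$ as above, the Dirac inequality shows that no other unitary representation contributes. The geometric side is a finite sum over elliptic classes. By Harish-Chandra's character and limit formulae, each term is an exponential polynomial in $\mu$. Its bases are the orderings of the eigenvalues $t$ of $\beta^*$ on $\mathcal{E}$ at a fixed point of the class.

If $t$ is extreme, the fixed point $x$ is isolated, because the cotangent space is $\Sym^2\mathcal{E}$. Its term is then the trace on the fibre of the automorphic bundle, divided by $\prod_{a\leq b}(1-t_at_b)$ and multiplied by the coefficient $h(x)$ of the double coset. By Weyl's formula for $GL_n$ this is $(-1)^dh(x)E_\mu(t_x,\eta_x)$. Let $\Fix$ now denote the set of these fixed points.

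On the right of (\ref{spectral}) the quotient is compact. The trace is a finite sum, over conjugacy classes $\gamma$, of a volume times an orbital integral, together denoted $b(\gamma)$, times the value at $\gamma$ of a finite-dimensional character. The Weyl denominators of types $C_n$ and $B_n$ have ratio $\Delta$. So this character has an extreme base only if $\gamma$ has eigenvalues $1$ and $t_\gamma^{\pm1}$ with $t_\gamma$ extreme, and its extreme part is then $\Delta(t_\gamma,\eta_\gamma)E_\mu(t_\gamma,\eta_\gamma)$, for either choice of $\eta_\gamma$. Put $\eps_0=(-1)^d\eps_1$. Summing over such $\gamma$, the extreme parts of (\ref{spectral}) give, by (\ref{minus}),
\begin{equation}\label{relation}
(-1)^d\sum_{x\in\Fix}h(x)\Psi(t_x,\eta_x)=\frac12\sum_\gamma b(\gamma)\Delta(t_\gamma,\eta_\gamma)\bigl[\Psi(t_\gamma,\eta_\gamma)+\eps_0i^{-n}\Psi(-t_\gamma,i^n\eta_\gamma)\bigr]
\end{equation}
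for $\Psi=E_\mu$. The functions $\mu\mapsto E_\mu(t,\eta)$ belonging to distinct multisets $t$ are linearly independent. Hence (\ref{relation}) holds for \emph{every} function $\Psi$ on the pairs that occur, provided it is symmetric in $t$ and odd in $\eta$. We take
\[
\Psi(t,\eta)=\chi(p^{mn/2}/\eta)\,\Theta_\xi(t),
\]
where $\Theta_\xi$ is the character of $G$ with highest weight $\xi$. The next two paragraphs show that $p^{mn/2}/\eta\in\G$ for the pairs that occur, and identify the two sides.

\paragraph{The left-hand side.} A point $x\in\Fix$ is the unique fixed point in Siegel space of a rational semisimple element. It is therefore a CM point and has good reduction. The quasi-isogeny $p^m\beta^{-1}$ is an isogeny at $p$, and it is \'etale because its eigenvalues $p^m/t_a$ on $\mathcal{E}$ are units. So $x$ lies on our integral model. Conversely, on that model $\pi_1$ is \'etale and $d\pi_2=0$ modulo $p$, so each fixed point over $\F$ lifts uniquely, and its lift is extreme. As in Lemma \ref{bijection}, reduction identifies $\Fix$ with the fixed points on the ordinary locus.

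At $x$, the map $p^m\beta^{-1}$ acts on $\mu_{p^\infty}^n$ with determinant $p^{mn}/\eta_x^2\in\Z_p^\times$. The lifted correspondence thus acts on the fibre of $C_{K,r}$ by $p^{mn/2}/\eta_x\in\G$. By Fujiwara's theorem, for large $m$ the left side of (\ref{relation}) is the trace of our Hecke operator times $\Phi^m$ on $\sum_a(-1)^{a-d}[H^a(\xi,\chi)]$.

\paragraph{The right-hand side.} The Satake transforms of $R$ and $K_puK_p$ have leading coefficients $cp^{n(n+1)/2}$ and $p^{n^2/2}$, where $c$ is a root of unity depending on the lift chosen. So $R'^m$ is $(cp^{n/2})^m[K_pu^mK_p]$ plus smaller double cosets. The smaller ones contain no element with $n$ eigenvalues of valuation $-m$.

Suppose that $\gamma\in K_pu^mK_p$ has $n$ such eigenvalues. The Fitting decompositions of the integral operators $p^m\gamma^{\pm1}$ give two dual isotropic summands of the lattice, so $\gamma$ is $K_p$-conjugate into $u^mGL(L)$. On the other hand, if $\gamma\in Ju^mJ$, then $p^m\gamma$ preserves $L$ modulo $p^r$ and is invertible there. So $\gamma$ has $n$ eigenvalues of valuation $-m$, and their eigenspace reduces to $L$ modulo $p^r$.

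It follows that, for $\gamma$ with $t_\gamma$ extreme, each coset $gK_p$ with $g^{-1}\gamma g\in K_pu^mK_p$ contains exactly one coset $gJ$ with $g^{-1}\gamma g\in Ju^mJ$. No other class meets $Ju^mJ$. For a conjugate $u^ma$ of $\gamma$ we have $\det a=p^{mn}/\eta_\gamma^2$, so $p^{mn/2}/\eta_\gamma\in\G$. By Weyl's formula the character of $W$ is $\Delta\Theta_\xi$, so $\tr\varrho(u^ma)=\Delta(t_\gamma,\eta_\gamma)\Psi(t_\gamma,\eta_\gamma)$. The trace formula at level $J$ therefore reads
\[
\sum_\gamma b(\gamma)\Delta(t_\gamma,\eta_\gamma)\Psi(t_\gamma,\eta_\gamma)=(cp^{n/2})^m\tr(h'U^m).
\]
This is the trace of our Hecke operator times $\Phi^m$ on $S(\xi,\chi)$.

Finally, $\Psi(-t,i^n\eta)=(-1)^{|\xi|}\chi(i)^{-n}\Psi(t,\eta)$. So the right side of (\ref{relation}) is this trace multiplied by
\[
\tfrac12\bigl(1+\eps_0(-1)^{|\xi|}(i\chi(i))^{-n}\bigr).
\]
The two virtual modules in the theorem thus have the same traces for every element of $\mathcal{H}$ and all large $m$. Since $\Phi$ is invertible on both, the traces agree for all $m$, and the theorem follows. \qed

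\begin{thebibliography}{99}

\bibitem{Crew} R.~Crew, `\'Etale $p$-covers in characteristic $p$', {\em Compositio Math.} \textbf{52} (1984).

\bibitem{Deligne} P.~Deligne, `La conjecture de Weil, II', {\em Publ. Math. IH\'ES} \textbf{52} (1980).

\bibitem{FC} G.~Faltings \& C.-L.~Chai, {\em Degeneration of Abelian Varieties}, Springer (1990).

\bibitem{Fujiwara} K.~Fujiwara, `Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture', {\em Invent. Math.} \textbf{127} (1997).

\bibitem{GI} W.~T.~Gan \& A.~Ichino, `The Shimura--Waldspurger correspondence for $Mp_{2n}$', {\em Ann. of Math.} \textbf{188} (2018).

\bibitem{GS} W.~T.~Gan \& G.~Savin, `Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence', {\em Compositio Math.} \textbf{148} (2012).

\bibitem{Hida86} H.~Hida, `Iwasawa modules attached to congruences of cusp forms', {\em Ann. Sci. \'Ecole Norm. Sup.} \textbf{19} (1986).

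\bibitem{Hida95} H.~Hida, `On $\Lambda$-adic forms of half integral weight for $SL(2)_{/\Q}$', in {\em Number Theory (Paris, 1992--93)}, London Math. Soc. Lecture Note Ser. \textbf{215} (1995).

\bibitem{Ihara} Y.~Ihara, `Hecke polynomials as congruence $\zeta$ functions in elliptic modular case', {\em Ann. of Math.} \textbf{85} (1967).

\bibitem{Ishimoto} H.~Ishimoto, `The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters', {\em Int. Math. Res. Not.} (2024).

\bibitem{KM} N.~Katz \& B.~Mazur, {\em Arithmetic Moduli of Elliptic Curves}, Ann. of Math. Studies \textbf{108}, Princeton (1985).

\bibitem{Li} W.-W.~Li, `La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. IV. Distributions invariantes', {\em Ann. Inst. Fourier} \textbf{64} (2014).

\bibitem{MW} B.~Mazur \& A.~Wiles, `Analogies between function fields and number fields', {\em Amer. J. Math.} \textbf{105} (1983).

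\bibitem{Mercuri} S.~Mercuri, `$p$-adic $L$-functions on metaplectic groups', {\em J. London Math. Soc.} \textbf{102} (2020).

\bibitem{Miyake} T.~Miyake, {\em Modular Forms}, Springer (1989).

\bibitem{Niwa} S.~Niwa, `On Shimura's trace formula', {\em Nagoya Math. J.} \textbf{66} (1977).

\bibitem{Ramsey} N.~Ramsey, `Geometric and $p$-adic modular forms of half-integral weight', {\em Ann. Inst. Fourier} \textbf{56} (2006).

\bibitem{SV} R.~Schoof \& M.~van der Vlugt, `Hecke operators and the weight distributions of certain codes', {\em J. Combin. Theory Ser. A} \textbf{57} (1991).

\bibitem{Shimura73} G.~Shimura, `On modular forms of half integral weight', {\em Ann. of Math.} \textbf{97} (1973).

\bibitem{Shimura74} G.~Shimura, `On the trace formula for Hecke operators', {\em Acta Math.} \textbf{132} (1974).

\bibitem{Shin} S.~W.~Shin, `Counting points on Igusa varieties', {\em Duke Math. J.} \textbf{146} (2009).

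\bibitem{Ulmer} D.~Ulmer, `$L$-functions of universal elliptic curves over Igusa curves', {\em Amer. J. Math.} \textbf{112} (1990).

\bibitem{Weissman} M.~Weissman, `$L$-groups and parameters for covering groups', {\em Ast\'erisque} \textbf{398} (2018).

\bibitem{Wiles} A.~Wiles, `On ordinary $\lambda$-adic representations associated to modular forms', {\em Invent. Math.} \textbf{94} (1988).

\end{thebibliography}
\end{document}
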